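# The homotopy automorphisms of the genus zero Deligne–Mumford operad

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the derived endomorphism space of the operad of stable genus zero curves, integrally, rationally and at every prime. It is homotopy discrete, and it is the corresponding version of Drinfeld's Grothendieck–Teichmüller monoid. We deduce the kernel of the $\widehat{GT}$-action constructed by Boavida de Brito, Horel and Robertson, and we confirm their expectation that this action extends the étale Galois action.

## 1. Introduction

Let $M$ be the operad with $M(n)=\overline{\mathcal M}_{0,n+1}(\mathbb C)$, whose compositions glue stable curves. Its homology $\mathrm{HyperCom}$ governs tree level cohomological field theories. Let $E$ be the Fulton–MacPherson model of the little 2-disks operad. Adding the point $\infty$ to a configuration in $\mathbb C$ defines a map of operads $q:E\to M$.

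### Previous results

Fresse [Fr1] identified the homotopy automorphisms of the rationalization of $E$ with a Grothendieck–Teichmüller group. Horel [H1, H2] did so for the profinite and $p$-adic completions. Framed versions are due to Boavida de Brito–Horel–Robertson [BHR] and Horel–Willwacher [HW], and a cyclic version to Robertson–Singh [RS]. All these operads consist of aspherical spaces, so the problem reduces to one about groupoids.

The spaces $M(n)$ are simply connected, and much less was known about $M$. Drummond-Cole [DC] proved that $M$ is the homotopy quotient of the framed little disks by the circle. From this, [BHR] constructed an action of $\widehat{GT}$ on the profinite completion $\widehat M$ and proved that it is **nontrivial**. They suggested, without proof, that it restricts to the étale action of $G_{\mathbb Q}=\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$. To my knowledge, neither the kernel of this action nor the automorphism group of $M$, or of any of its completions, has been determined.

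### New results

Let $R$ be $\mathbb Z$, $\mathbb Q$ or $\mathbb Z_p$. Write $X_R$ for the Bousfield–Kan completion at $\mathbb Z$, $\mathbb Q$ or $\mathbb F_p$ respectively. In particular $M_{\mathbb Z}\simeq M$.

Let $\underline{GT}(R)$ be Drinfeld's monoid [Dr] of pairs $(\lambda,f)$ satisfying the pentagon and hexagon equations. Here $\lambda\in1+2R$, and $f$ lies in the closed commutator subgroup of the pronilpotent, Malcev or pro-$p$ completion of the free group on $x,y$. Let $GT(R)$ be its group of units.

**Theorem A.** *The derived mapping space $\mathrm{Map}(M_R,M_R)$ has contractible components, and its monoid of components is $\underline{GT}(R)$. In particular*
$$\mathrm{Aut}^h(M_R)\simeq GT(R).$$
*The endomorphism $\bar g$ corresponding to $g\in\underline{GT}(R)$ is characterized by $\bar g\,q\simeq q\,g$.*

**Theorem B.**

1. *We have $\mathrm{Aut}^h(\widehat M)\simeq\prod_pGT(\mathbb Z_p)$. The action of [BHR] is the natural map $\widehat{GT}\to\prod_pGT(\mathbb Z_p)$.*
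2. *The restriction of that action to $G_{\mathbb Q}$ agrees with the étale action, as a homotopy coherent action of a discrete group.*
3. *The kernel of the Galois action on $M_{\mathbb Z_p}$ is the kernel of the outer action on the pro-$p$ fundamental group of $\mathbb P^1_{\overline{\mathbb Q}}\smallsetminus\{0,1,\infty\}$. The action of $\widehat{GT}$ on $\widehat M$ is not faithful, and it does not factor through the cyclotomic character.*

### Method

We view $\mathrm{HyperCom}$ as a homotopy quotient, as do Dotsenko, Shadrin and Tamaroff [DST]. They compute the homotopy quotient by a Batalin–Vilkovisky operator $\Delta$ of finite order by comparison with an operator subject to *no* order condition. The Koszul complex of the unconstrained operator is acyclic, so all the homology comes from the order condition. They also replace $\psi$-classes by algebraic formulas.

Both devices have analogues here. The Leray spectral sequence of the map from the framed little disks to $M$ starts from $\mathrm{HyperCom}$ with an unconstrained $\Delta$ freely adjoined (§4; compare [KMS]). We prove that such an operator is invisible to the deformation theory of $E$ (§3). It follows that maps $E\to M_R$ lift to $E_R$, uniquely up to a circle (§§5–6). The arguments of §3 are in the style of Pirashvili's functor homology [Pi].

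## 2. Conventions and quoted facts

Operads are indexed by nonempty finite sets and are *reduced*: the only unary operation is the identity. Mapping spaces are derived. A free operad is generated by operations without symmetries.

An operad $P$ in spaces is equivalently the product-preserving functor
$$O\longmapsto\mathrm{Hom}(O,P)=\prod_eP(I_e)$$
on finitely generated free set operads $O$, where $e$ runs over the generators and $I_e$ is the set of inputs of $e$ (see [H2, §4]). Composing with completion defines $P_R$.

**(F1) Cochains.** Let $k$ be $\mathbb Z$, $\mathbb Q$ or $\overline{\mathbb F}_p$, according to $R$. Let $\mathsf{Alg}$ be the $\infty$-category of derived binomial rings in the first case, and of unbounded $E_\infty$-algebras over $k$ in the other two. The forgetful functor from $\mathsf{Alg}$ to complexes detects equivalences and preserves sifted colimits. For a connected finite complex $X$ there is a natural equivalence
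$$X_R\simeq\mathrm{Map}_{\mathsf{Alg}}(C^*(X;k),k).$$
For nilpotent spaces of finite type this is proved in [KSZ], [BG] and [Ma] respectively. It extends to $X$ because the Bousfield–Kan tower $\{X_s\}$ consists of complete nilpotent spaces of finite type, and $C^*X\simeq\operatorname{colim}C^*X_s$ [BK, III.5–6].

Thus a map $P\to P'_R$ is the same as a map $C^*P'\to C^*P$ of $\mathsf{Alg}$-valued functors. We compose such maps in this sense.

**(F2) Braids.** The operad $\mathrm{PaB}$ of parenthesized braids is a cofibrant groupoid model of $E$. For an operad $Q$ in groupoids, $\mathrm{Map}(E,BQ)$ is the nerve of the following groupoid ([Fr1, §I.6.2], [H1, §6]).

- An object is a triple $(\mu,c,\alpha)$. Here $\mu$ is an object of $Q(2)$, and $c,\alpha$ are a braiding and an associator for $\mu$ satisfying the pentagon and both hexagons.
- A morphism out of this object is any morphism $\mu\to\mu'$ in $Q(2)$. Its target is obtained by transporting $c$ and $\alpha$.

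We have $E_R\simeq B\mathrm{PaB}_R$, where $\mathrm{PaB}_R$ is obtained by completing the pure braid groups. This follows from the case of free groups [BK, IV.5] and the fibre lemma [BK, II.5], applied to the Fadell–Neuwirth fibrations, whose lower central series are exact [FR].

The monoid $\underline{GT}(R)$ is the set of maps $\mathrm{PaB}\to\mathrm{PaB}_R$ that fix the objects. Its product, obtained by extending maps continuously, is the composition in (F1).

Finally, fix a simplicial set operad $O_\bullet$, free in each degree and weakly equivalent to $E$. Fix also a vertex $m\in O_0(2)$.

## 3. Operators with no order condition

In §§3–4, $k$ is an arbitrary field. Put $I_+=I\sqcup\{*\}$.

### Modules

A *module* $N$ assigns a vector space $N(I)$ to each nonempty finite set, contravariantly with respect to pointed surjections $f:I_+\to J_+$. These are the infinitesimal bimodules over $\mathrm{Com}$. Think of $N(I)$ as a space of multilinear expressions in variables $a_i$. The map $f^*$ substitutes $\prod_{f(i)=j}a_i$ for $a_j$ and multiplies the result by $\prod_{f(i)=*}a_i$.

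Let $A=k[a_i:i\in I]$, with augmentation ideal $\bar A$. Taking multilinear parts of natural $A$-modules gives modules. We need two examples.

- The multilinear part $U_n$ of $A\otimes\bar A^{\otimes n}$ satisfies $\mathrm{Hom}(U_n,N)=N(n)$, so it is projective.
- Let $\Omega^{\otimes r}$ be the multilinear part of $(\Omega^1_A)^{\otimes_Ar}$, for $r\ge1$. For a representation $V$ of $S_r$, put $\Omega^V=\Omega^{\otimes r}\otimes_{S_r}V$. This is exact in $V$, since $S_r$ permutes a basis of $\Omega^{\otimes r}(I)$ freely.

**Definition.** A module $N$ is *nonlocal* if it extends to a contravariant functor on all pointed maps and has decompositions
$$N(I)=\bigoplus_{\nu}N(I)_\nu,\qquad N(I)_0=0,\qquad f^*N(J)_\nu\subset N(I)_{\nu f}.$$
Here $\nu$ runs over the functions $I_+\to\mathbb N$ with $\nu(*)=0$.

The basic example is spanned by the expressions $\prod_{i\notin S}a_i\cdot\Delta(\prod_{i\in S}a_i)$, where $\Delta$ is subject only to $\Delta(1)=0$. In this example $\nu$ is the indicator function of $S$.

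**Lemma 3.1.** *If $N$ is nonlocal, then $\mathrm{Ext}^*(\Omega^V,N)=0$ for all $r\geq1$ and all $V$.*

*Proof.* Let $\mathcal H$ be the normalized Hochschild complex of $A$ with its initial term $A$ removed, so that $\mathcal H_n=A\otimes\bar A^{\otimes(n+1)}$. Let $\mathcal H^{(r)}$ be the multilinear part of $\mathcal H^{\otimes_Ar}$. It is a complex of projective modules.

By Hochschild–Kostant–Rosenberg, $H_n(\mathcal H)=\Lambda^{n+1}\Omega^1_A$, which is free over $A$. By Künneth, $H_0(\mathcal H^{(r)})=\Omega^{\otimes r}$, and every $H_n(\mathcal H^{(r)})$ has the form $\Omega^V$.

*We first show that $\mathrm{Hom}(\mathcal H^{(r)},N)$ is acyclic.* Its terms are the spaces $N(n_1+\dots+n_r)$ with all $n_j\geq 1$. The variables form $r$ ordered blocks, each with its own Hochschild differential $\sum(-1)^id^i$. A coface either repeats one value of $\nu$ or adds a zero at an end of its block. The complex therefore splits according to the set of blocks on which $\nu$ is not identically zero. This set is nonempty because $N_0=0$.

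Fix a summand and one such block. Let $\ell\ge0$ be the number of initial zeros of $\nu$ in that block. Its cofaces $d^0,\dots,d^\ell$ raise $\ell$ by one, and all other terms of the differential preserve $\ell$. Filtering by total degree minus $\ell$, we reduce to the differential
$$\partial=\sum_{i=0}^{\ell}(-1)^id^i.$$
Let $\sigma$ set the last of these $\ell$ initial variables equal to $1$. Formally, $\sigma$ is induced by the injection omitting that variable, and $\sigma=0$ if $\ell=0$. Then $\sigma d^\ell=\mathrm{id}$, and $\sigma d^i=d^i\sigma$ for $i<\ell$. Hence $\sigma\partial-\partial\sigma=(-1)^\ell\,\mathrm{id}$, which proves acyclicity.

*We now induct on the Ext degree.* Suppose that $\mathrm{Ext}^i(\Omega^V,N)=0$ for all $i<c$, all $r$ and all $V$. Consider the spectral sequence
$$\mathrm{Ext}^i(H_n(\mathcal H^{(r)}),N)\Longrightarrow H^{i+n}\mathrm{Hom}(\mathcal H^{(r)},N)=0.$$
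The term $(i,n)=(c,0)$ supports no differential, and by hypothesis it receives none. So $\mathrm{Ext}^c(\Omega^{\otimes r},N)=0$.

For general $V$, choose an exact sequence $0\to V'\to W\to V\to0$ with $W$ free over $k[S_r]$. In the exact sequence
$$\mathrm{Ext}^{c-1}(\Omega^{V'},N)\to\mathrm{Ext}^c(\Omega^V,N)\to\mathrm{Ext}^c(\Omega^W,N)$$
both outer terms vanish. ∎

### Derivations

For $J\subset I$, let $\rho:I_+\to(I/J)_+$ collapse $J$ to a new element $\star$. Let $\tau:I_+\to J_+$ send $I\smallsetminus J$ to $*$.

A *derivation* from a set operad $O$ to a module $N$ is an equivariant family of maps $\delta:O(I)\to N(I)$, for $|I|\ge2$, such that
$$\delta(o\circ_\star o')=\rho^*\delta(o)+\tau^*\delta(o').$$
Each $u\in N(1)$ gives an *inner* derivation
$$\delta_u(o)=u\Big(\prod_ia_i\Big)-\sum_iu(a_i)\prod_{j\ne i}a_j .$$

**Theorem 3.2.** *If $N$ is nonlocal, then $u\mapsto\delta_u$ is a quasi-isomorphism from $N(1)$, placed in degree zero, to the cochain complex $\mathrm{Der}(O_\bullet,N)$.*

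*Proof.* Let $\mathcal D(O)$ be the module corepresenting $\mathrm{Der}(O,-)$. For free $O$ it is a sum of modules $U_n$, one for each generator. Inner derivations correspond to a map $\mathcal D(O)\to U_1$. Consider the complex of projectives
$$K=\big(\cdots\to\mathcal D(O_1)\to\mathcal D(O_0)\to U_1\big),$$
with $U_1$ in degree zero. We must show that $\mathrm{Hom}(K,N)$ is acyclic. By Lemma 3.1 and the hyper-Ext spectral sequence, it suffices to prove
$$H_{2r-2}(K)\cong(\Omega^{\otimes r})_{S_r}\quad(r\ge1),\qquad H_{\mathrm{odd}}(K)=0.\tag{1}$$

Let $\mathcal P$ be a reduced dg operad with a map to $\mathrm{Com}$. Let $\mathsf B\mathcal P$ be its bar construction, including the trivial tree, and let $\kappa:\mathsf B\mathcal P\to\mathrm{Com}$ be the induced twisting morphism. Put
$$K(\mathcal P)=\bigoplus_{n\ge1}\mathsf B\mathcal P(n)\otimes_{S_n}U_n.$$
Give it the differential for which $\mathrm{Hom}(K(\mathcal P),-)$ is the usual deformation complex, that is, the convolution complex twisted by $[\kappa,-]$ [LV, §6.4]. The terms involving $\kappa$ lower $n$, and $-\otimes_{S_n}U_n$ is exact. So we may replace $\mathsf B\mathcal P$ by any quasi-isomorphic subcooperad without changing the homology.

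If $\mathcal P=kO$ is free, the trivial tree and the generators span such a subcooperad. Hence the natural projection $K(kO)\to(\mathcal D(O)\to U_1)$ is a quasi-isomorphism. By Eilenberg–Zilber, $K\simeq K(\mathcal P)$, where $\mathcal P$ is the operad of chains on $O_\bullet$. Filtering by the number of vertices gives a spectral sequence of modules with first page $K(\mathrm{Ger})$, where $\mathrm{Ger}=H_*(E;k)$.

The operad $\mathrm{Ger}=\mathrm{Com}\circ\mathrm{Lie}_1$ is Koszul over every field (see [Fr2]). Writing $\vee$ for the Koszul dual cooperad, we have $\mathrm{Ger}^\vee=\mathrm{Lie}_1^\vee\circ\mathrm{Com}^\vee$, and $\mathrm{Lie}_1^\vee(r)$ is the trivial representation in degree $2r-2$.

The morphism $\kappa$ kills the bracket. By the Leibniz rule, replacing $\mathsf B\mathrm{Ger}$ by $\mathrm{Ger}^\vee$ therefore gives the standard complex (compare [Ta])
$$\bigoplus_{r\ge1}(L^{\otimes_Ar})_{S_r}[2r-2],$$
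where $L=\bigoplus_n\mathrm{Com}^\vee(n)\otimes_{S_n}U_n$ is the multilinear Harrison complex.

The natural map $L^{\otimes_Ar}\to\Omega^{\otimes r}$ is a quasi-isomorphism. Indeed, filtering by degree in the coefficient factor $A$ reduces this to the acyclicity of the Koszul complex $\mathrm{Com}^\vee\circ_\kappa\mathrm{Com}$. In each arity both sides are bounded complexes of free $k[S_r]$-modules, so the map remains a quasi-isomorphism on coinvariants.

The second page is therefore given by the formulas in (1). It lies in even total degrees, so the spectral sequence degenerates. ∎

## 4. The Leray algebra of the framed little disks

For $|I|\ge2$, let $F(I)$ be the Kimura–Stasheff–Voronov space [KSV]. Its points are stable curves with a tangent ray at every marked point, and with a ray in the tensor product of the two tangent lines at every node. Composition glues curves and tensors the two rays at the new node.

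In arities at least two, $F\cong E\rtimes S^1$ as operads [GS]. In particular $F(I)\cong E(I)\times(S^1)^I$. The map $q$ factors as
$$E\xrightarrow{\ \iota\ }F\xrightarrow{\ \pi\ }M.$$

Put
$$H(I)=H^*(M(I);k),\qquad G(I)=H^*(M(I),R^*\pi_*k),$$
graded by total degree. Below, $S$ and $T$ are nonempty subsets of $I$. They *cross* if they are neither disjoint nor nested.

For $1<|S|<|I|$, let $D_S$ be the corresponding boundary divisor and $x_S$ its class. For the remaining $S$ put $D_S=M(I)$, and put $x_{\{i\}}=-\psi_i$ and $x_I=-\psi_\infty$. Keel's presentation [Ke] and the genus zero formulas for $\psi$-classes give
$$H(I)=k[x_S]\Big/\Big(x_Sx_T\ \text{ for crossing }S,T;\quad\sum_{S\ni i,j}x_S\ \text{ for }i,j\in I\Big).\tag{2}$$
The case $i=j$ is included.

**Proposition 4.1.** *There are classes $\theta_S$ of degree one such that*
$$G(I)=H(I)\otimes\Lambda[\theta_S]\big/\big(x_S\theta_T,\ \theta_S\theta_T\ \text{ for crossing }S,T\big).\tag{3}$$
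*Use (2) and (3) also for $|I|\leq1$, so that $G(1)=\Lambda[\theta]$. Then $G$ is a covariant functor on all pointed maps $f:I_+\to J_+$, by the formula*
$$f_*y_S=\sum_{T\subset J,\ f^{-1}T=S}y_T\qquad(y=x\text{ or }\theta).$$
*Operadic composition induces the map $G(I)\to G(I/J)\otimes G(J)$ given by*
$$y_S\longmapsto\rho_*y_S\otimes1+1\otimes\tau_*y_S.\tag{4}$$

*Proof.* The map $\pi$ is the fibre product over $M(I)$ of maps $\pi_S$. For $1<|S|<|I|$, the map $\pi_S$ is the real oriented blow-up of $D_S$. Otherwise it is the circle bundle of rays at a marked point.

In all cases $R^0\pi_{S*}k=k$ and $R^1\pi_{S*}k=k_{D_S}$, and the higher direct images vanish. Let $\theta_S$ be the generator of $R^1$ given by the complex orientation. Proper base change and Künneth give
$$G(I)=\bigoplus_{\mathcal S}H^*\Big(\bigcap_{S\in\mathcal S}D_S\Big)\prod_{S\in\mathcal S}\theta_S,\tag{5}$$
where $\mathcal S$ runs over the families with no crossing pair.

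Composition identifies $M(I/J)\times M(J)$ with $D_J$. For $y=x$, formula (4) is the usual restriction formula. Its only case with two terms is $S=J$, where it says that the normal bundle is the tensor product of the tangent lines at the node. For $y=\theta$, it is checked on fibres. There, composition multiplies the two circles at the new node and is the identity on the other circles.

Next, restriction induces an isomorphism
$$H(I)/(x_T:T\text{ crosses }J)\cong H(I/J)\otimes H(J).$$
To see this, use $x_{\{\star\}}\otimes1+1\otimes x_J$ as a generator on the right in place of $1\otimes x_J$. Then eliminate $x_{\{\star\}}\otimes 1$ using the relation with $i=j=\star$. The remaining generators and relations are those on the left.

By iteration, the cohomology ring in each summand of (5) is the quotient of $H(I)$ by all $x_T$ such that $T$ crosses a member of $\mathcal S$. This proves (3).

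Preimages of noncrossing sets do not cross, so $f_*$ preserves the quadratic relations. It sends $\sum_{S\ni i,j}x_S$ to $\sum_{T\ni f(i),f(j)}x_T$, which is a relation or an empty sum. Functoriality is immediate from the formula. ∎

By (5), the dual of $G$ is $\mathrm{HyperCom}$ with a square-zero unary operator $\Delta$ freely adjoined. The family $\mathcal S$ lists the edges of a tree that carry $\Delta$.

Give $G(I)$ an additional $\mathbb N^I$-grading, in which $x_S$ has degree $0$ and $\theta_S$ has degree the indicator function of $S$. It has two properties.

- **(G1)** Its degree zero part is the subfunctor $H(I)$.
- **(G2)** The map $f_*:G(I)\to G(J)$ is homogeneous when $G(J)$ is regraded by $\nu\mapsto\nu f$.

## 5. The comparison theorem

Since $M(2)$ is a point, $F(2)$ is a product of three circles. Let $\chi:F(2)\to S^1$ record the ray at $\infty$. Then $\chi^*\theta=\theta_{\{1,2\}}$, and $\chi$ restricts to a homeomorphism on $E(2)$. Let $\mathrm{ev}$ denote evaluation of an operad map at $m$.

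**Theorem 5.1.** *The map*
$$(\pi_*,\ \chi\circ\mathrm{ev}):\mathrm{Map}(E,F_R)\longrightarrow\mathrm{Map}(E,M_R)\times S^1_R$$
*is an equivalence.*

We need a standard fact about connected graded-commutative algebras $B$ over a field. Put $QB=\bar B/\bar B^2$. Let $\mathcal R_\bullet B\to B$ be the comonad resolution by free algebras, and let $\mathrm{AQ}_j(B)=\pi_jQ\mathcal R_\bullet B$ be André–Quillen homology.

**Lemma 5.2.** *(a) We have $\mathrm{AQ}_j(B\otimes B')=\mathrm{AQ}_j(B)\oplus\mathrm{AQ}_j(B')$.*

*(b) A map of simplicial connected graded algebras is a weak equivalence if, for every $j$, it becomes one after applying $\mathrm{AQ}_j$ in each simplicial degree.*

*Proof.* A map between degreewise free simplicial algebras is a weak equivalence if and only if it induces one on $Q$. Indeed, the filtration by powers of $\bar B$ is finite in each internal degree, with quotients $\mathrm{Sym}^r(QB)$. The functors $\mathrm{Sym}^r$ preserve weak equivalences of simplicial vector spaces, because these are homotopy equivalences. This proves "if". The converse follows by induction on the internal degree.

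For (a), apply this to $\mathcal R_\bullet B\otimes\mathcal R_\bullet B'\to\mathcal R_\bullet(B\otimes B')$. For (b), apply it to the diagonals of the comonad resolutions. ∎

*Proof of Theorem 5.1.* Let $O$ be a finitely generated free operad with a chosen binary element $m$. Put
$$X_O=\mathrm{Hom}(O,F),\qquad Y_O=\mathrm{Hom}(O,M).$$
These are connected finite complexes. We have a natural map $X_O\to Y_O\times S^1$ over $Y_O$. We extend all algebraic functors of $(O,m)$ below to arbitrary free operads by filtered colimits, and then evaluate them on $O_\bullet$.

**Step 1: reduction to cochains.** We have $E\simeq\operatorname{hocolim}O_\bullet$. By (F1),
$$\mathrm{Map}(E,F_R)\simeq\mathrm{Map}_{\mathsf{Alg}}\big(|C^*X_{O_\bullet}|,k\big),$$
and similarly for $M$. The realization $|-|$ is computed in complexes. So it suffices to show that
$$|C^*(Y_{O_\bullet}\times S^1)|\longrightarrow|C^*X_{O_\bullet}|\tag{6}$$
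is a quasi-isomorphism. Over $\mathbb Z$ this can be checked after derived tensor product with each prime field. We may therefore assume that $k$ is a field.

**Step 2: reduction to Leray algebras.** By Künneth, the Leray algebras of $Y_O\times S^1$ and $X_O$ over $Y_O$ are
$$\mathcal G'(O)=\Big(\bigotimes_eH(I_e)\Big)\otimes\Lambda[\theta],\qquad\mathcal G(O)=\bigotimes_eG(I_e).$$
We claim that it suffices to show that
$$\mathcal G'(O_\bullet)\longrightarrow\mathcal G(O_\bullet)\tag{7}$$
is a weak equivalence of simplicial algebras.

Filter both sides of (6) by the truncations $\tau_{\le t}$ of the direct image complexes on $Y_O$. Filter each resulting quotient $R\Gamma(Y_O,R^t)$ by its own truncations $\tau_{\le s}$. These filtrations are natural, increasing and exhaustive, and they begin at zero. The final quotients are shifts of the bigraded components of (7). Realization is exact and commutes with filtered colimits, so induction on $s$ and $t$ proves the claim.

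**Step 3: linearization.** We apply Lemma 5.2(b) to (7). Fix $j$ and an internal degree, and let $\Phi(B)$ be the linear dual of that component of $\mathrm{AQ}_j(B)$. By Proposition 4.1, $\Phi G$ and $\Phi H$ are contravariant functors on all pointed maps.

An element $o\in O(I)$ induces a map $G(I)\to\mathcal G(O)$, and hence a map $\Phi\mathcal G(O)\to\Phi G(I)$. By (4) and Lemma 5.2(a), these maps assemble to a natural map
$$\Phi\mathcal G(O)\longrightarrow\mathrm{Der}(O,\Phi G).$$
It is an isomorphism, since both sides equal $\prod_e\Phi G(I_e)$. The same holds for $H$. It remains to show that
$$\mathrm{Der}(O_\bullet,\Phi G)\longrightarrow\mathrm{Der}(O_\bullet,\Phi H)\times\Phi(\Lambda[\theta])\tag{8}$$
is a quasi-isomorphism. The second component of (8) is $\delta\mapsto\chi_*\delta(m)$.

**Step 4: vanishing.** The comonad resolution inherits the $\mathbb N^I$-grading of $G(I)$. By (G1), its degree zero part is the resolution of $H(I)$. Thus $\Phi G\to\Phi H$ is surjective, and its kernel $N$ is the sum of the components with $\nu\ne0$. By (G2), $N$ is nonlocal. Also $N(1)=\Phi(\Lambda[\theta])$.

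The first component of (8) is degreewise surjective, with kernel $\mathrm{Der}(O_\bullet,N)$. So we need only show that
$$\mathrm{Der}(O_\bullet,N)\to N(1),\qquad\delta\mapsto\chi_*\delta(m),$$
is a quasi-isomorphism. By Theorem 3.2, it suffices to check that $\chi_*\delta_u(m)=u$.

The three terms of $\delta_u(m)$ come from the three pointed surjections $\{1,2\}_+\to\{1\}_+$. The one giving $u(a_1a_2)$ sends $\theta_{\{1,2\}}$ to $\theta$. The other two send it to zero. Hence $\chi_*\delta_u(m)=u$. ∎

## 6. Proof of Theorem A

**Lemma 6.1.** *The map $\iota_*:\mathrm{Map}(E,E_R)\to\mathrm{Map}(E,F_R)$ is an equivalence.*

*Proof.* The framings define an operad map $F\to\mathbb T$, where $\mathbb T(I)=(S^1)^I$ for $|I|\ge2$. Its fibre over the identity elements is $E$. In each arity it is a product projection, so $E_R\to F_R\to\mathbb T_R$ is still a fibre sequence. We show that $\mathrm{Map}(E,\mathbb T_R)$ is contractible.

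Apply (F2) to the one-object groupoids with automorphism groups $R^I$. For an associator $\alpha=(a,b,d)$, the pentagon reads
$$(0,a,b,d)-(a,a,b,d)+(a,b,b,d)-(a,b,d,d)+(a,b,d,0)=0.$$
This says that $b=0$. A morphism $(u,v)\in R^2$ changes $\alpha$ by $\pm(u,0,-v)$. So each object admits exactly one morphism to an object with $\alpha=0$.

When $\alpha=0$, the hexagons for a braiding $c=(s,t)$ read
$$(s,s,t)=(s,0,t)+(0,s,t),\qquad(s,t,t)=(s,t,0)+(s,0,t).$$
Their only solution is $c=0$. The groupoid is therefore contractible. ∎

**Corollary 6.2.** *The map $\underline{GT}(R)\to\mathrm{Map}(E,M_R)$, $g\mapsto qg$, is an equivalence.*

*Proof.* By Theorem 5.1 and Lemma 6.1,
$$(q_*,\mathrm{ev}):\mathrm{Map}(E,E_R)\longrightarrow\mathrm{Map}(E,M_R)\times E(2)_R$$
is an equivalence. So $q_*$ identifies the homotopy fibre of $\mathrm{ev}$ with $\mathrm{Map}(E,M_R)$. By (F2), $\mathrm{ev}$ is modelled by the covering of groupoids $(\mu,c,\alpha)\mapsto\mu$. Its fibre is the set $\underline{GT}(R)$. ∎

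The next lemma is a form of Drummond-Cole's theorem [DC]. We include a proof for our particular map $q$, which is invariant under the rotation action of $S^1$ on $E$.

**Lemma 6.3.** *For every reduced operad $P$, the map $q^*:\mathrm{Map}(M,P)\to\mathrm{Map}(E,P)^{hS^1}$ is an equivalence.*

*Proof.* For a reduced operad $Z$, let $\partial_nZ$ be the homotopy colimit of the products $\prod_{v}Z(I_v)$ over the poset of trees with $n$ labelled leaves and at least one internal edge. Let $T_n(Z)$ be the space of maps $Z\to P$ of operads truncated at arity $n$.

The Boardman–Vogt resolution is built by freely attaching $Z(n)$ along $\partial_nZ$, for $n=2,3,\dots$. Hence $\mathrm{Map}(Z,P)=\operatorname{holim}T_n(Z)$, and there are natural homotopy pullback squares (see [BM], [GW])
$$\begin{array}{ccc}T_n(Z)&\to&\mathrm{Map}(Z(n),P(n))^{hS_n}\\ \downarrow&&\downarrow\\ T_{n-1}(Z)&\to&\mathrm{Map}(\partial_nZ,P(n))^{hS_n}.\end{array}$$

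For $Z=E$ and $Z=M$, the products above are the closed boundary strata. They are subcomplexes, and their nonempty intersections are again strata. So $\partial_nZ$ is equivalent to the actual boundary of $Z(n)$.

The circle acts freely on $E(n)$. The map $E(n)/S^1\to M(n)$ is a surjection of compact Hausdorff spaces which preserves the boundaries and is bijective on the interiors. Thus there is an $S_n$-equivariant homotopy pushout
$$M(n)\simeq E(n)/S^1\ \cup_{\partial_nE/S^1}\ \partial_nM.$$

Take $S^1$-homotopy fixed points in the square for $E$, and compare it with the square for $M$. By the pushout formula, if $T_{n-1}(M)\to T_{n-1}(E)^{hS^1}$ is an equivalence, then so is $T_n(M)\to T_n(E)^{hS^1}$. Both sides are points for $n=1$. Induct and pass to the limit. ∎

*Proof of Theorem A.* The spaces $M(n)$ are simply connected, so completion is a homology localization on them. With Lemma 6.3 this gives
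$$\mathrm{Map}(M_R,M_R)\simeq\mathrm{Map}(M,M_R)\simeq\mathrm{Map}(E,M_R)^{hS^1}.$$
By Corollary 6.2, $\mathrm{Map}(E,M_R)$ is homotopy discrete. Since $BS^1$ is simply connected, this space is equivalent to its homotopy fixed points. Restriction along $q$ is therefore an equivalence
$$\mathrm{Map}(M_R,M_R)\simeq\mathrm{Map}(E,M_R)\simeq\underline{GT}(R).$$

So each $g$ determines a unique class $\bar g$ with $\bar gq\simeq qg$, and every class arises from exactly one $g$. Finally $\bar g\bar hq\simeq\bar gqh\simeq qgh$, so $\bar g\bar h=\overline{gh}$. ∎

## 7. Proof of Theorem B

**(1)** The space underlying the profinite completion of a simply connected finite complex is the product of its $p$-completions. Hence
$$\mathrm{Map}(\widehat M,\widehat M)\simeq\prod_p\mathrm{Map}(M,M_{\mathbb Z_p})\simeq\prod_p\underline{GT}(\mathbb Z_p).$$

In [BHR], $M$ is the homotopy quotient of $E\rtimes S^1$ by its unary circle. Among reduced operads, this quotient corepresents $\mathrm{Map}(E,-)^{hS^1}$. By Lemma 6.3 we may identify it with $M$ so that its map from $E$ is $q$.

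Their action extends the action on the framed operad, which in turn extends the usual action on $\widehat{\mathrm{PaB}}$. So every $\gamma\in\widehat{GT}$ satisfies $\gamma q\simeq q\gamma$. By Theorem A, $\gamma$ acts on $M_{\mathbb Z_p}$ through its image in $GT(\mathbb Z_p)$.

**(2)** Let $\Pi$ be the free pro-$p$ group on $x,y$. We first recall why $GT(\mathbb Z_p)\to\mathrm{Out}(\Pi)$ is injective. The pair $(\lambda,f)$ acts by
$$x\mapsto x^\lambda,\qquad y\mapsto f^{-1}y^\lambda f.$$
If this automorphism is inner, then $\lambda=1$. The centralizers of $x$ and $y$ are the closed subgroups they generate, so $f=y^bx^a$ for some $a,b\in\mathbb Z_p$. Since $f$ lies in the commutator subgroup, $f=1$.

Consequently Ihara's homomorphism $G_{\mathbb Q}\to GT(\mathbb Z_p)$ [Ih] is the unique lift of the outer Galois action on $\Pi$, the pro-$p$ fundamental group of $\mathbb P^1_{\overline{\mathbb Q}}\smallsetminus\{0,1,\infty\}$.

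We use two facts from logarithmic geometry.

- Give $\overline{\mathcal M}_{0,n+1}$ the log structure defined by its boundary divisors and by the tangent lines at the marked points with their zero sections. These log schemes form an operad over $\mathbb Q$. Its map to the Deligne–Mumford operad has Kato–Nakayama realization $\pi:F\to M$ [Va].
- For a fine saturated log scheme of finite type over $\mathbb C$, log étale cochains with finite coefficients agree naturally with cochains on the Kato–Nakayama space [KN].

Extend $\sigma\in G_{\mathbb Q}$ to an automorphism of $\mathbb C$. By these facts, it induces automorphisms $\sigma_F$ and $\sigma_M$ of the $p$-completions in the sense of (F1), with $\pi\sigma_F\simeq\sigma_M\pi$. Here $\sigma_M$ is the étale action.

By Lemma 6.1 and (F2), we have $\sigma_F\iota\simeq\iota g$ for some $g\in\underline{GT}(\mathbb Z_p)$. Then $\sigma_Mq\simeq qg$. So $\sigma_M=\bar g$, and $g$ is invertible.

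In arity three, forgetting the log structure coming from the marked points gives a map, defined over $\mathbb Q$, to $\mathbb P^1$ with log structure along $\{0,1,\infty\}$. Its realization, composed with $\iota$, is $E(3)\to E(3)/S^1$. On pro-$p$ fundamental groups this is the quotient of the pure braid group by its centre, which is $\Pi$.

The relation $\sigma_F\iota\simeq\iota g$ now shows that $g$ and $\sigma$ have the same outer action on $\Pi$. So $g$ is Ihara's image of $\sigma$.

By (1), the two actions of $G_{\mathbb Q}$ therefore give the same homomorphism to $\pi_0\mathrm{Aut}^h(\widehat M)$. Since $\mathrm{Aut}^h(\widehat M)$ is homotopy discrete, they agree coherently.

**(3)** The description of the kernel follows from (2) and the injectivity of $GT(\mathbb Z_p)\to\mathrm{Out}(\Pi)$.

The fixed field of this kernel is a nonabelian pro-$p$ extension of $\mathbb Q(\mu_{p^\infty})$ [AI]. So the image of $G_{\mathbb Q}$ in $\prod_pGT(\mathbb Z_p)$ is nonabelian and prosolvable. Because the image is nonabelian, the action does not factor through the cyclotomic character. Because $G_{\mathbb Q}$ embeds in $\widehat{GT}$ [Ih] and is not prosolvable, the action is not faithful. ∎
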